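# Virasoro conformal blocks are computed by topological recursion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the genus expansion of a Virasoro conformal block is computed, to all orders, by topological recursion on its Seiberg–Witten (Hitchin) curve. This holds for generic momenta, on Riemann surfaces of any genus, in any pants decomposition, and with irregular punctures of rank 1 or 1/2. At central charge $c=1$ the recursion is that of Chekhov, Eynard and Orantin, and the theorem proves the conjecture of Kozçaz, Pasquetti and Wyllard. For every other $c$ it is the refined topological recursion, whose existence on these curves we also prove.

## 1. Introduction

Fuji, Manabe and Watabiki [FMW] construct string field Hamiltonians whose amplitudes obey the Chekhov–Eynard–Orantin (CEO) recursion [EO] on the Seiberg–Witten curves of $SU(2)$ gauge theories. The claim that these amplitudes compute the gauge theories [FMW, §3.3.4] rests on a 2010 conjecture of Kozçaz, Pasquetti and Wyllard [KPW], extended to irregular blocks in [AFKMY]. It says that the recursion computes $c=1$ conformal blocks, including those with degenerate insertions. By the AGT correspondence [AGT], it then computes Nekrasov partition functions.

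The best previous results that I know of are the following.

- **Low orders.** The leading order of the Nekrasov function is the Seiberg–Witten prepotential [NO, NY]. Exponentiation of blocks is shown in [BDK], and in all genera in [GH]. The one-loop term is studied in [HM].
- **Half of the curve.** Whittaker vectors are computed by the recursion on a rational "half Seiberg–Witten curve" [BBCC, BCU]. Related refined results on rational curves are in [CDO]. For the full curve, even in the pure theory, the statement is described as expected in [BCU] and is still posed as a conjecture in [T].
- **Other routes.** Matrix model representations [DV, KS] give derivations for special blocks and gauge theories. The remodeling theorem [EO2, FLZ] covers five-dimensional toric analogues. Neither applies to a general surface or channel.
- **The refined recursion.** It was proposed in [CE], constructed on rational curves in [KO], and formulated on hyperelliptic curves in [O]. On curves of positive genus, the existence of a solution of its loop equations is a conjecture of [O].

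We prove the correspondence to all orders, on the full curve, for all surfaces, channels and central charges.

The idea of reading Ward identities as loop equations for a free field appears in [CER]. The difficulty is that a Virasoro block has no globally defined free field. We use one only in the necks of the pants decomposition, where Verma modules are Fock modules. Separately, we solve loop equations on the compact spectral curve. The two solutions agree because a quadratic differential on the sphere with at most three simple poles is zero. The comparison gives convergence on the algebraic side and symmetry on the geometric side.

## 2. The theorem

Throughout, $\oint$ includes the factor $1/2\pi i$, and $g\in\frac12\mathbb Z_{\ge0}$. Fix $\beta\in\mathbb C$.

### 2.1 Conformal blocks

Take a finite connected graph, with loops allowed. Each half-edge $h$ is either a leg or part of an edge $e=\{h,\bar h\}$. Each vertex $v$ carries a sphere $C_v$. Each half-edge at $v$ carries a point $p_h\in C_v$, a Möbius coordinate $x_h$ vanishing at $p_h$, and a momentum $a_h\ne0$. The points are distinct, and $a_{\bar h}=-a_h$.

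There are two kinds of vertices. Each has a quadratic differential $\phi_v$ and a divisor $D_v$ of degree 3.

- A **pair of pants** has three half-edges, with $a_1\pm a_2\pm a_3\neq0$. The only poles of $\phi_v$ are double poles $a_h^2\,dx_h^2/x_h^2+\cdots$, and $D_v=p_1+p_2+p_3$.
- A **cap** has one half-edge and parameters with $\Lambda_1^2\ne4a_h^2\Lambda_2$. Here $\phi_v=(a_h^2+\Lambda_1x_h+\Lambda_2x_h^2)\,dx_h^2/x_h^2$ and $D_v=p_h+2\infty_v$, where $\infty_v$ is the pole of $x_h$.

In both cases $\sqrt{\phi_v}$ has exactly two branch points.

Let $M_h$ be the Verma module over $\mathbb C((\hbar))$ with
$$c=1-6\beta^2,\qquad \Delta_h=a_h^2/\hbar^2-\beta^2/4,$$
and put $T^h(x)=\sum_k L^h_kx^{-k-2}$.

Let $\rho_v$ be the usual three-point form, or Whittaker covector, on $\bigotimes_{h\in v}M_h$. It equals 1 on the highest weight vector and is characterized by the **Ward identity**: for each $u$, the series $\rho_v(T^h(x_h)u)\,dx_h^2$ are the expansions of a single rational quadratic differential on $C_v$. This differential is holomorphic away from the $p_h$, except that on a cap it equals
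$$\big(\hbar^{-2}(\Lambda_2+\Lambda_1/x_h)\rho_v(u)+O(x_h^{-2})\big)dx_h^2$$
at $\infty_v$.

Let $S_e=\sum_Nq_e^NS_{e,N}$, where $S_{e,N}\in M_h\otimes M_{\bar h}$ is the inverse Shapovalov form at level $N$. Let $S$ be the tensor product of the $S_e$ and the highest weight vectors of the legs. Put $q_h=q_e$ for $h\in e$, and $q_h=0$ for a leg. Then
$$(L_k^h-q_h^kL^{\bar h}_{-k})S=0\quad(k\ge1),\qquad q_e\partial_{q_e}S=(L_0^h-\Delta_h)S\quad(h\in e).\tag{1}$$
With $\rho=\bigotimes_v\rho_v$, the **conformal block** is the formal series
$$Z=\rho(S)=1+O(q).$$

### 2.2 The spectral curve

Rescale the $x_h$ so that the discs $|x_h|\le2$ are disjoint and contain no zero of $\phi_v$. This only rescales the $q_e$ and $\Lambda_i$.

For small $q$, form $C_q$ by replacing the two discs of each edge by the *neck*
$$\{x_hx_{\bar h}=q_e,\ |x_h|\le2,\ |x_{\bar h}|\le2\}.$$
The Möbius coordinates form a projective atlas. From now on $x$ denotes a coordinate of this atlas, and we identify differentials with their coefficients.

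Let $D$ be the sum of the leg points and the divisors $2\infty_v$, and let $\mathcal K$ be the dualizing sheaf. Taking double-pole coefficients at the nodes of $C_0$ gives an exact sequence
$$0\to\bigoplus_v\mathcal K_{C_v}^2(D_v)\to\mathcal K_{C_0}^2(D)\to\bigoplus_e\mathbb C\to0 .$$
Each $\mathcal K_{C_v}^2(D_v)\cong\mathcal O(-1)$ has no cohomology. By Grauert's theorem, the following hold near $q=0$:

- $H^1(C_q,\mathcal K^2(D))=0$.
- The spaces $H_q=H^0(C_q,\mathcal K^2(D))$ form a holomorphic vector bundle whose rank is the number of edges.
- Holomorphic families of principal parts away from the nodes, taken modulo $\mathcal K^2(D)$, are realized by holomorphic families of quadratic differentials.

Consider the quadratic differentials whose only principal parts modulo $\mathcal K^2(D)$ are those of the $\phi_v$ along $D$. They form an affine space over $H_q$. At $q=0$, the period of the square root around a node is the square root of the double-pole coefficient. The implicit function theorem therefore gives a unique holomorphic family $\phi$ extending $(\phi_v)$ with
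$$\oint_{|x_h|=1}\sqrt\phi=a_h .$$

Let $\pi:\Sigma\to C_q$ be the compact double cover on which $\lambda=\sqrt\phi=y\,dx$ is single-valued. Let $\sigma$ be its involution and $R$ its ramification set.

Fix a polydisc $\mathbb D$ about $q=0$ on which all of the above holds. Take it so small that the zeros of $\phi$ stay simple and outside the necks and leg discs, and that $\psi\mapsto(\oint_{|x_h|=1}\psi/\lambda)_e$ is an isomorphism on $H_q$. The polydisc does not depend on $\beta$. Statements about the whole curve $\Sigma$ refer to $q\in\mathbb D$ with all $q_e\neq0$.

Over each neck and leg disc there is a *distinguished sheet*, on which $\lambda$ has period $a_h$. On it, let $U_h$ be the annulus $1<|x_h|<2$ and $A_h$ the circle $|x_h|=r$, for some $r\in(1,2)$. The *body* of $v$ is the preimage of $C_v\setminus\bigcup_h\{|x_h|\le1\}$. It is connected.

Choose a half-edge $h$ in each edge $e$ and put $A_e=A_h$. The complement $\Sigma^\circ$ of all the $A_e$ and $\sigma A_e$ has one connected planar component for each vertex. So these cycles span a $\sigma$-invariant Lagrangian subspace of $H_1(\Sigma)$. Let $B$ be the fundamental bidifferential normalized on them. For $z\in\Sigma^\circ$, integrate within $\Sigma^\circ$ to define
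$$\eta(z_0,z)=\int_{\sigma z}^zB(z_0,\cdot),\qquad K(z_0,z)=\frac{\eta(z_0,z)}{4\lambda(z)}.$$

### 2.3 The recursion

The initial terms are
$$W_{0,1}=\lambda,\qquad W_{\frac12,1}=-\tfrac\beta2\,\partial_x\log y\,dx,\qquad W_{0,2}(z,w)=\tfrac12\big(B(z,w)-B(\sigma z,w)\big).$$
Put $W^\circ_{0,2}=W_{0,2}-\frac{dx\,dx'}{2(x-x')^2}$ near the diagonal, and $W^\circ_{g,n}=W_{g,n}$ when $2g-2+n>0$. For $I=(z_1,\dots,z_n)$ define
$$
\begin{aligned}
P_{g,n}(z;I)={}&W^\circ_{g-1,n+2}(z,z,I)+\beta\,\partial_xW_{g-\frac12,n+1}(z,I)\\
&+\sum_{\substack{g_1+g_2=g\\ I_1\sqcup I_2=I}}W_{g_1,|I_1|+1}(z,I_1)\,W_{g_2,|I_2|+1}(z,I_2).
\end{aligned}\tag{2}
$$
For $2g-1+n>0$, write $P_{g,n}=2\lambda W_{g,n+1}+\mathrm{Rec}_{g,n}$. Then $\mathrm{Rec}_{g,n}$ involves only terms $W_{g',n'}$ with $2g'+n'\le2g+n$.

Under a Möbius change $u(x)$, the coefficient of $W_{\frac12,1}$ transforms as $W\mapsto Wu'-\frac\beta2u''/u'$. It follows that $W_{\frac12,1}^2+\beta\partial W_{\frac12,1}$ is a quadratic differential, and so is $2W_{\frac12,1}f+\beta\partial f$ for any one-form $f$. Hence $\mathrm{Rec}_{g,n}$ is a quadratic differential in $z$.

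The **refined recursion** is the formula of [KO, O], written over our base curve:
$$W_{g,n+1}(z_0,I)=\Big(\sum_{j=0}^n\big(\operatorname*{Res}_{z=z_j}-\operatorname*{Res}_{z=\sigma z_j}\big)-\sum_{p\in R}\operatorname*{Res}_{z=p}\Big)K(z_0,z)\,\mathrm{Rec}_{g,n}(z;I).\tag{3}$$

The **CEO recursion** (see [DM] for a general base curve) starts from $\omega_{0,2}=B$. With the prime excluding factors of type $(0,1)$, it reads
$$\omega_{g,n+1}(z_0,I)=\sum_{\phi(p)=0}\operatorname*{Res}_{z=p}K(z_0,z)\Big(\omega_{g-1,n+2}(z,\sigma z,I)+{\sum}'\omega_{g_1}(z,I_1)\,\omega_{g_2}(\sigma z,I_2)\Big).\tag{4}$$
Its free energies for $g\ge2$ are
$$\mathcal F_g=\frac1{2-2g}\sum_{\phi(p)=0}\operatorname*{Res}_p\Phi\,\omega_{g,1},\qquad d\Phi=\lambda .$$

### 2.4 Degenerate insertions

If $\alpha^2+\beta\alpha=1$, let $V_\alpha(x)$ be the level-two degenerate vertex operator of weight $\frac34\alpha^2-\frac12$ that shifts the momentum by $\alpha\hbar/2$, normalized to have leading coefficient 1.

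Fix a half-edge $h$ and roots $\alpha_1,\dots,\alpha_k$. If $h$ is not a leg, assume $\sum\alpha_i=0$. Put $a'=a_h-\frac\hbar2\sum\alpha_i$. Let $\Psi$ be the block obtained by inserting $V_{\alpha_1}(x_1)\cdots V_{\alpha_k}(x_k)$ at $h$, as a map from momentum $a'$ to momentum $a_h$.

Let $z_i$ be the distinguished lift of $x_h=x_i$, and put $\int_\Theta=\sum_i\alpha_i\int_{z_*}^{z_i}$, with paths on the distinguished sheet. For a leg, $z_*$ lies over $p_h$. Otherwise its choice is irrelevant. Finally put
$$W^\circ_{0,1}=\lambda-a_h\frac{dx_h}{x_h},\qquad W^\circ_{\frac12,1}=W_{\frac12,1}-\frac\beta2\frac{dx_h}{x_h}.$$

**Theorem.** *For all data as above, the following hold.*

**(A)** *The recursion (3) defines symmetric meromorphic differentials $W_{g,n}$ on $\Sigma^n$ for $2g-2+n>0$. Their poles lie only on $z_i\in R$ and $z_i=\sigma z_j$.*

**(B)** *We have $\log Z=\sum_g\hbar^{2g-2}F_g(q)$. Every $F_g$ converges on $\mathbb D$. It is determined by $F_g(0)=0$ and*
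$$q_e\partial_{q_e}F_g=\oint_{A_h}x_hP_{g,0}\,dx_h-a_h^2\delta_{g,0}+\tfrac{\beta^2}4\delta_{g,1}\qquad(h\in e).\tag{5}$$

**(C)** *As formal series,*
$$\frac\Psi Z=\prod_ix_i^{\alpha_i(a'/\hbar+\beta/2)}\prod_{i<j}(x_i-x_j)^{\alpha_i\alpha_j/2}\,\exp\sum_{g\ge0,\ n\ge1}\frac{\hbar^{2g-2+n}}{n!}\int_\Theta\!\cdots\!\int_\Theta W^\circ_{g,n}.$$

**(D)** *If $c=1$, the terms with $g\notin\mathbb Z$ vanish, $W_{g,n}=\omega_{g,n}$ for $2g-2+n>0$, and*
$$F_g(q)=\mathcal F_g(q)-\mathcal F_g(0)\qquad(g\ge2).$$

For $g=0$, equation (5) is Matone's relation for the Seiberg–Witten prepotential. Parts (C) and (D) give the conjecture of [KPW], with the shift of the external momentum made explicit.

## 3. The free field in the necks

### 3.1 Fock modules

For each half-edge take a field $J^h(x)=\sum_k J_k^hx^{-k-1}$ with
$$[J_k,J_m]=\tfrac k2\delta_{k+m,0},\qquad J_0^h=a_h/\hbar+\beta/2.$$
On its Fock module, $T={:}J^2{:}+\beta\partial J$ has central charge $c$ and highest weight $\Delta_h$. For $k\neq0$,
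$$L_k=(2a_h/\hbar-\beta k)J_k+\sum_{j\ne0,k}J_jJ_{k-j}.\tag{6}$$
Since $\hbar L_{-k}=2a_hJ_{-k}+O(\hbar)$, the map from $M_h$ to the Fock module is invertible at each level. We identify the two modules.

By (6), the nondegenerate pairing of $M_h$ and $M_{\bar h}$ for which $J_k^\dagger=-J_{-k}$ ($k\neq0$) is the Shapovalov form. Hence
$$S_e=\exp\Big(-\sum_{k>0}\frac{2q_e^k}kJ^h_{-k}J^{\bar h}_{-k}\Big)\mathbf 1,\qquad J_k^hS=-q_h^kJ^{\bar h}_{-k}S\quad(k>0).\tag{7}$$
We also have
$$[L_k,J(x)]=\partial_x(\xi J)-\tfrac\beta2\xi'',\qquad \xi=x^{k+1}.\tag{8}$$
Accordingly, for a vector field $\xi$, define the Lie derivative in the $i$-th variable by
$$\mathcal L^i_\xi W_{g,n}=\partial_{x_i}\Big(\xi(x_i)W_{g,n}-\delta_{(g,n),(\frac12,1)}\tfrac\beta2\,\xi'(x_i)\Big).\tag{9}$$
The expression in brackets does not depend on the choice of the Möbius coordinate $x_i$.

### 3.2 Cumulants

Put $\langle X\rangle=\rho(XS)/Z$ and
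$$\kappa(X_1,\dots,X_n)=\partial_{t_1}\cdots\partial_{t_n}\log\big\langle(1+t_1X_1)\cdots(1+t_nX_n)\big\rangle\Big|_{t=0}.$$
The following standard rules follow from this definition.

1. $\kappa(XY,X_I)=\kappa(X,Y,X_I)+\sum_{I_1\sqcup I_2=I}\kappa(X,X_{I_1})\,\kappa(Y,X_{I_2})$.
2. $\kappa(\dots,X,Y,\dots)-\kappa(\dots,Y,X,\dots)=\kappa(\dots,[X,Y],\dots)$.
3. A cumulant with at least two arguments vanishes if one argument is a scalar, if $S$ is an eigenvector of the last, or if $\rho$ is an eigenvector of the first.

In particular, cumulants of three or more modes of $J$ are symmetric.

**Lemma 1.** *A cumulant of $n$ modes of $J$ lies in $\hbar^{n-2}\mathbb C[[\hbar,q]]$. Also $\log Z\in\hbar^{-2}\mathbb C[[\hbar,q]]$.*

This is a form of exponentiation; compare [BDK, GH, BBCC].

*Proof.* First let $q=0$, so that the vertices decouple. The only nonzero cumulants containing a non-negative mode are $\kappa(J_0)=O(\hbar^{-1})$ and $\kappa(J_k,J_{-k})=k/2$. For negative modes we use induction on the total level $N$.

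Consider $\kappa(J^h_{-k},X)$ at level $N$, where $X=(X_1,\dots,X_n)$ consists of negative modes. We claim that
$$\kappa(L^h_{-k},X)=O(\hbar^{n-2}).\tag{10}$$
On a cap, $\rho_v$ is an eigenvector of $L_{-k}$ with eigenvalue $O(\hbar^{-2})$, which gives (10).

On a pair of pants, take the vector field that is $(x_h^{1-k}+O(x_h))\partial_{x_h}$ at $p_h$, is holomorphic elsewhere, and vanishes at the other two points. The residue theorem expresses $\rho_vL^h_{-k}$ as a combination of the $\rho_vL^{h'}_m$ with $m\ge0$, with coefficients independent of $\hbar$. Move $L_m^{h'}$ to the right using rule 2 and (8). For $n\geq1$ this leaves cumulants of $n$ modes or scalars, of lower level. For $n=0$ it leaves the weights $\Delta_{h'}$. This proves (10).

On the other hand, (6) and rule 1 give
$$
\begin{aligned}
\kappa(L_{-k}^h,X)={}&(2a_h/\hbar+\beta k)\,\kappa(J_{-k},X)+\sum_{0<j<k}\kappa(J_{-j},J_{j-k},X)\\
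&+\sum_{i,j:\ X_i=J^h_{-j}}j\,\kappa(J_{-k-j},X\setminus X_i)+O(\hbar^{n-2}).
\end{aligned}
$$
The last term collects products of cumulants of lower level.

Take as unknowns the level-$N$ cumulants, multiplying one with $m$ arguments by $\hbar^{2-m}$. Choosing one distinguished argument in each gives a finite square linear system over $\mathbb C[[\hbar]]$. Modulo $\hbar$, it is triangular with respect to $m$, with diagonal entries $2a_h\neq0$. So its solution lies in $\mathbb C[[\hbar]]$, which completes the induction.

For general $q$, put $f_v=\log\rho_v(e^{\sum t_{h,k}J^h_{-k}}\mathbf 1)$. By (7),
$$\rho\big(e^{\sum t_{h,k}J^h_{-k}}S\big)=\exp\Big(-\sum_{e,k}\frac{2q_e^k}k\partial_{t_{h,k}}\partial_{t_{\bar h,k}}\Big)\,e^{\sum_v f_v}.$$
Its logarithm is a sum over connected Feynman graphs, finite for each monomial in $q$ and $t$. A vertex of valence $m$ has weight $O(\hbar^{m-2})$. A graph with $V$ vertices, $E\ge V-1$ edges and $n\geq0$ legs therefore has weight $O(\hbar^{2E+n-2V})=O(\hbar^{n-2})$.

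This handles $\log Z$ and negative modes. Positive modes reduce to negative ones by (7) and rules 2 and 3. Zero modes are scalars. ∎

For any labels $h,h_1,\dots,h_n$ we can now write
$$\kappa\big(J^{h_1}(x_1),\dots,J^{h_n}(x_n)\big)=\sum_g\hbar^{2g-2+n}\,\mathsf W_{g,n},$$
$$\kappa\big(T^h(x),J^{h_1}(x_1),\dots,J^{h_n}(x_n)\big)=\sum_g\hbar^{2g-2+n}\,\mathsf P_{g,n}.$$
Below, a *coefficient* of $\mathsf P_{g,n}(x;I)$ or $\mathsf W_{g,n+1}(x,I)$ means the coefficient of a monomial in $q,x_1,\dots,x_n$. It lies in $\mathbb C((x))$. Let $\ell_{h,k}$ extract the term $x_h^{-k-2}$ from the series with label $h$.

**Lemma 2.**

1. *The $\mathsf W_{g,n}$ with $(g,n)\ne(0,2)$ are symmetric, and $\mathsf P,\mathsf W$ satisfy (2).*
2. *The residue of $\mathsf W_{g,n}$ in its first variable is $a_h$ for $(g,n)=(0,1)$, is $\beta/2$ for $(\frac12,1)$, and is zero otherwise.*
3. *As $h$ runs over the half-edges at $v$, each coefficient of $\mathsf P_{g,n}$ is the expansion of one rational quadratic differential on $C_v$. Away from the $p_h$ it is a section of $\mathcal K^2(D_v)$, after subtracting $\phi_v$ from $\mathsf P_{0,0}$.*
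4. *For $k\ge1$ and $\xi=x_h^{k+1}\partial_{x_h}=-q_h^kx_{\bar h}^{1-k}\partial_{x_{\bar h}}$,*
$$(\ell_{h,k}-q_h^k\ell_{\bar h,-k})\,\mathsf P_{g,n}=\sum_{i:\ h_i\in\{h,\bar h\}}\mathcal L^i_\xi\mathsf W_{g,n}.\tag{11}$$

*Proof.* Symmetry follows from rules 2 and 3. Equation (2) is rule 1 applied to $T={:}J^2{:}+\beta\partial J$. Item 2 holds because $J_0$ is a scalar. Item 3 follows from the Ward identity, since the cumulant is linear in the moments containing $T$; at a cap we also use rule 3. For item 4, move $L_k^h-q_h^kL_{-k}^{\bar h}$ to the right using (8), and apply (1). ∎

## 4. Solving the loop equations on the curve

We need three kinds of quadratic differentials on $C_q$.

- Let $\psi_e$ be the basis of $H_q$ with $\oint_{A_e}\psi_f/\lambda=\delta_{ef}$.
- Let $\psi_*$ have leading term $-\frac{\beta^2}4dx_h^2/x_h^2$ at each leg and be a section of $\mathcal K^2(D)$ elsewhere.
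- For $w\in\pi(\Sigma^\circ)$, let $G(x,w)$ be a section of $\mathcal K^2(D+w)$ in $x$ with principal part $1/(x-w)$.

Normalize the last two by $\oint_{A_e}\psi_*/\lambda=\oint_{A_e}G(\cdot,w)/\lambda=0$. By §2.2 they all exist, are unique, and depend holomorphically on $q\in\mathbb D$ over the bodies. In $w$, the kernel $G$ is a single-valued meromorphic vector field on $\pi(\Sigma^\circ)$.

For $2g-1+n>0$ we now *define* $W_{g,n+1}$ by
$$P_{g,n}=\sum_{i=1}^n\mathcal L^i_{G(x,\cdot)}W_{g,n}(I)+\delta_{(g,n),(1,0)}\psi_*+\sum_e\psi_e\oint_{A_e}\frac{\mathrm{Rec}_{g,n}}\lambda ,\tag{12}$$
$$W_{g,n+1}=\frac{P_{g,n}-\mathrm{Rec}_{g,n}}{2\lambda}.\tag{13}$$
Thus (2) holds, $P_{g,n}$ is pulled back from $C_q$, and $W_{g,n+1}$ has zero $A_e$-periods in $z$. We derive (3) in §5.

**Proposition 3.** *These differentials are independent of $r$ and have the following properties.*

- **(a)** *For $2g-2+n>0$, $W_{g,n}$ is symmetric and meromorphic on $\Sigma^n$, with poles only on $z_i\in R$ and $z_i=\sigma z_j$.*
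- **(b)** *On the bodies, away from its poles, $W_{g,n}$ extends holomorphically to all $q\in\mathbb D$.*
- **(c)** *For $n\ge2$, the integral of $W_{g,n}$ in any variable over any loop in $\Sigma^\circ$ avoiding the poles is zero.*
- **(d)** *On the annuli $U_h$, with variables ordered by decreasing modulus, the Taylor–Laurent expansions of $W_{g,n}$ and $P_{g,n}$ are $\mathsf W_{g,n}$ and $\mathsf P_{g,n}$.*

*Proof.* We use induction on $2g+n$. We first give the inductive step, for $W_{g,n+1}$ and $P_{g,n}$, and then treat the three initial terms.

**Step 1: poles in the first variable.** Formula (13) defines a meromorphic differential on $\Sigma\times(\Sigma^\circ)^n$. Fix a generic $I$.

The pole of $\mathrm{Rec}_{g,n}$ at $z=z_i$ comes from $2W_{0,2}(z,z_i)W_{g,n}(z,I\setminus z_i)$. When $(g,n)=(\frac12,1)$ there is also a contribution from $\beta\partial_xW_{0,2}$. The principal part is
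$$\partial_{x_i}\frac{W_{g,n}(I)}{x-x_i}-\delta_{(g,n),(\frac12,1)}\frac\beta{(x-x_i)^3}.\tag{14}$$
This is also the principal part of (12). So $W_{g,n+1}$ is regular at $z=z_i$.

At either point over a leg, $\lambda$ has a simple pole and $W_{\frac12,1}=\beta/2x+O(1)$. Both $P_{g,n}$ and $\mathrm{Rec}_{g,n}$ have at most simple poles, except when $(g,n)=(1,0)$. In that case both begin with $-\beta^2/4x^2$. So $W_{g,n+1}$ is regular there.

At an unramified point over $\infty_v$, both have at most double poles, while $\lambda$ has a double pole. So $W_{g,n+1}$ is regular there too.

Hence the poles in $z$ lie in $R\cup\sigma I$.

**Step 2: comparison.** Take all points on distinguished annuli, in the region
$$2>|x|>|x_1|>\dots>|x_n|>r.\tag{15}$$
There (12) and (13) are holomorphic, jointly with $q\in\mathbb D$, so they have Taylor–Laurent expansions.

By Step 1, $W_{g,n+1}(\cdot,I)$ is holomorphic on the distinguished sheet of every neck and leg disc. Its $A_e$-periods vanish. Its expansion therefore has zero residue at every half-edge.

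By (14), $\operatorname{Res}_{x=x_i}\xi P_{g,n}=\mathcal L^i_\xi W_{g,n}$. Apply the residue theorem to $\xi P_{g,n}$ on a neck or leg disc, with $\xi=x_h^{k+1}\partial_{x_h}$ and $k\geq1$. This shows that $P_{g,n}$ satisfies (11). By induction the right-hand side is the same as for $\mathsf P_{g,n}$. So the difference $\delta P=P_{g,n}-\mathsf P_{g,n}$ satisfies
$$\ell_{h,k}\,\delta P=q_h^k\,\ell_{\bar h,-k}\,\delta P\qquad(k\ge1).\tag{16}$$

In particular, each coefficient of $\delta P$, and hence of $P_{g,n}$, has only finitely many negative powers of $x_h$. Each coefficient of $P_{g,n}$ is a section of $\mathcal K^2(D_v)$ outside the discs $|x_h|\le r$. It therefore extends to a rational differential on $C_v$, with further poles only at the $p_h$.

By (13), the coefficients of $W_{g,n+1}$ also lie in $\mathbb C((x_h))$. Equation (2) and the induction hypothesis now give
$$\delta P=2y\,\delta W,\qquad \delta W=W_{g,n+1}-\mathsf W_{g,n+1}.$$
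By Lemma 2, $\delta W$ has zero residue at every half-edge.

Suppose $\delta P\neq0$. Choose a nonzero coefficient $\theta$ of minimal total degree in $q$, on some $C_v$. By (16), $\theta$ has at most double poles at the $p_h$. The corresponding coefficient of $\delta W$ is $\theta/(2\sqrt{\phi_v})$. Its residue $\ell_{h,0}\theta/(2a_h)$ vanishes, so these poles of $\theta$ are at most simple. Thus
$$\theta\in H^0(C_v,\mathcal K^2(D_v))=H^0(\mathbb P^1,\mathcal O(-1))=0,$$
a contradiction. This proves (d).

**Step 3: symmetry.** The series $\mathsf W_{g,n+1}$ is symmetric, and by Step 2 it converges absolutely on (15) for every choice of labels. So it converges for every strict ordering of the moduli. The domain of absolute convergence of a Laurent series is logarithmically convex. The series therefore converges on the whole product of the annuli $r<|x_i|<2$, and $W_{g,n+1}$ is symmetric there.

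Every component of $\Sigma^\circ$ contains such an annulus. By analytic continuation, $W_{g,n+1}$ is symmetric on $(\Sigma^\circ)^{n+1}$.

**Step 4: removing the cuts.** Let $n\ge1$, and integrate (12) and (13) in $z_1$ over a loop in $\Sigma^\circ$. The term $\mathcal L^1_GW_{g,n}$ is exact by (9). In every other term, $z_1$ occurs in an earlier $W$ with at least two arguments. So the integral vanishes by induction, and symmetry gives (c).

In particular, $W_{g,n+1}(\cdot,I)$ has no residues at the points $\sigma z_i$. Its $A_e$-periods therefore vanish for every radius $r$. For $n=0$ this last statement is immediate.

The solutions for two radii differ by $\psi/\lambda$ with $\psi\in H_q$. This difference has zero $A_e$-periods, so it is zero. The solutions therefore patch to a symmetric meromorphic differential on $\Sigma^{n+1}$.

Step 1 and symmetry identify its polar divisor, which proves (a). Formulas (12) and (13) give (b) away from the singular loci of their individual terms. Hartogs' theorem extends (b) across those loci that are not poles.

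**The initial terms.** For $W_{0,1}$ we have $P_{0,0}=\phi$. At $q=0$, $\mathsf W_{0,1}=a_h/x_h+O(1)$ and $\mathsf W_{0,1}^2=\mathsf P_{0,0}$. Lemma 2 then gives $\mathsf P_{0,0}=\phi_v$ and $\mathsf W_{0,1}=y$ at $q=0$. Step 2 applies with $2y$ replaced by $y+\mathsf W_{0,1}$.

For $W_{\frac12,1}$ we have $P_{\frac12,0}=0$. Since $y$ has winding number $-1$ on $A_h$, the period of $W_{\frac12,1}$ is $\beta/2$, as in Lemma 2. So Step 2 applies.

For $W_{0,2}$, the form $2\lambda W_{0,2}$ is $\sigma$-invariant and differs from $\mathcal L^1_G\lambda$ by an element of $H_q$. The period normalizations force this element to vanish. This gives (b), and Step 2 applies. Property (c) follows from the normalization of $B$ and the planarity of $\Sigma^\circ$. ∎

## 5. Proof of (A), (B) and (C)

**Proof of (B).** By (1), $q_e\partial_{q_e}\log Z=\langle L_0^h\rangle-\Delta_h$. Lemma 1 and Proposition 3(d) turn this into (5). The right-hand side is holomorphic on $\mathbb D$, so $F_g$ converges there. ∎

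In the same way,
$$q_e\partial_{q_e}\langle J(w)\rangle=\kappa(J(w),L_0^h)=\kappa(L_0^h,J(w))-\langle[L_0^h,J(w)]\rangle .$$
By (8) and (14), subtracting the commutator moves the contour defining $L_0^h$ inside $w$. Hence
$$q_e\partial_{q_e}W_{g,1}(w)=\oint_{z\in A_h}x_hP_{g,1}(z;w)\,dx_h ,\tag{17}$$
with the derivative taken at fixed $\pi(w)$. This holds first for $w$ in the annuli, at radius greater than $r$. By analytic continuation it holds over all of $C_v\setminus\bigcup_{h'}\{|x_{h'}|\le r\}$, for every $v$.

**Lemma 4.** *For $2g-2+n>0$, the periods of $W_{g,n}$ over $A_e$ and $\sigma A_e$ vanish.*

*Proof.* By construction and Proposition 3(c), only $\oint_{\sigma A_e}W_{g,1}$ remains. Compute it at a radius greater than $r$. It is holomorphic on $\mathbb D$. By (17), (2) and Proposition 3(c), it is killed by every $q_f\partial_{q_f}$, so it is constant.

Apply Proposition 3(d) both to our graph at $q=0$ and to the single vertex $v$ with all its half-edges regarded as legs. The two forms $W_{g,1}$ have the same expansion, so they agree on the body of $v$. By Proposition 3(a), the second is holomorphic on both sheets over each leg disc. So the constant is zero. ∎

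**Proof of (A).** It remains to show that our differentials satisfy (3). Let $\mathcal R$ be the combination of residues in (3), and write $W=W_{g,n+1}$. By (13),
$$K\,\mathrm{Rec}_{g,n}=KP_{g,n}-\tfrac12\eta W .$$

The one-form $KP_{g,n}$ is $\sigma$-invariant, so its residues at $z_j$ and $\sigma z_j$ are equal. It is also regular on $R$. Over a zero of $\phi$, $K$ has at most a simple pole and $P_{g,n}$ vanishes to second order. At a ramified $\infty_v$, $K$ vanishes to third order and $P_{g,n}$ has at most a double pole. Thus $\mathcal R(KP_{g,n})=0$.

Since $d_z\eta=2W_{0,2}(z_0,z)$ is globally defined, $\eta$ jumps across each cut by a quantity independent of $z$. By Lemma 4, the residues of $\eta W$ sum to zero. Its poles lie in $\{z_0,\sigma z_0\}\cup\sigma I\cup R$. Therefore
$$\mathcal R(\eta W)=2\operatorname*{Res}_{z=z_0}\eta W=-2W(z_0,I).$$
This gives (3). ∎

**Proof of (C).** Let $\mathsf s_\alpha$ shift $J_0$ by $\alpha/2$. The free field operator
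$$\mathsf s_\alpha\,x^{\alpha J_0}\exp\Big(\alpha\sum_{m>0}\frac{J_{-m}x^m}m\Big)\exp\Big(-\alpha\sum_{m>0}\frac{J_mx^{-m}}m\Big)$$
is primary of weight $\alpha^2/4-\alpha\beta/2=\frac34\alpha^2-\frac12$. A primary operator of given weight between irreducible Verma modules is unique up to scale. So this operator is $V_\alpha(x)$.

Normal ordering $V_{\alpha_1}(x_1)\cdots V_{\alpha_k}(x_k)$ gives the prefactor in (C), the total momentum shift, and the operator
$${:}\exp\int_\Theta\big(J(x)-J_0/x\big)dx\,{:}\,.$$
The logarithm of its expectation is the generating series of normally ordered cumulants. By Proposition 3(d), these are the expansions of the $W^\circ_{g,n}$. ∎

## 6. Proof of (D)

Let $\beta=0$. Then $W_{\frac12,1}=0$, and by induction all terms with $g\notin\mathbb Z$ vanish.

**The differentials.** Suppose the earlier $W$ are odd under $\sigma$ in each variable. Then $\mathrm{Rec}_{g,n}$ is $\sigma$-invariant, so $W_{g,n+1}$ is odd by (13). The residues at $z_j$ and $\sigma z_j$ in (3) cancel.

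Suppose also that the earlier $W$ with $2g-2+n>0$ have poles only over zeros of $\phi$. Then at a ramified $\infty_v$ the form $\mathrm{Rec}_{g,n}$ has at most a double pole, so this point contributes nothing. Hence
$$W_{g,n+1}=-\sum_{\phi(p)=0}\operatorname*{Res}_{z=p}K\,\mathrm{Rec}_{g,n},$$
which again has poles only over zeros of $\phi$.

Write $B=W_{0,2}+B_+$. The even part $B_+$ is pulled back from a bidifferential on $C_q$ whose only pole is $\frac{dx\,dx'}{2(x-x')^2}$. Substitute this decomposition into the bracket in (4). In the sum of products, the terms linear in $B_+$ cancel by parity.

What remains is $-\mathrm{Rec}_{g,n}$, plus an extra term in two cases. For $\omega_{0,3}$ the extra term is $2B_+(z,z_1)B_+(z,z_2)$. For $\omega_{1,1}$ it is the regular part of $B_+$ on the diagonal. Both are pulled back from quadratic differentials holomorphic at the zeros of $\phi$, so they contribute no residue. Thus $W_{g,n+1}=\omega_{g,n+1}$.

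**The free energies.** Let $g\ge2$, fix $h\in e$, and put
$$\delta=q_e\partial_{q_e},\qquad \mathcal If=\oint_{z\in A_h}x_hf\,dx_h,\qquad \mathcal Df=\sum_{\phi(p)=0}\operatorname*{Res}_{w=p}\Phi(w)f(w).$$
Locally in $q$, the residues can be computed on contours that are fixed in the base curve. So $\mathcal F_g$ is holomorphic on $\mathbb D$, and
$$(2-2g)\,\delta\mathcal F_g=\mathcal D(\delta W_{g,1})+\sum_p\operatorname*{Res}_p\,(\delta\Phi)\,W_{g,1}.\tag{18}$$

We use the dilaton equation [EO], whose proof is local at the ramification points. In our conventions it states that $\mathcal D\,\omega_{g,n+1}=(2-2g-n)\,\omega_{g,n}$ for $n\geq1$ and $2g-2+n>0$. Also $\mathcal DW_{0,2}(z,\cdot)=0$. Applying these to (2) gives
$$
\begin{aligned}
\mathcal DP_{g,1}(z;\cdot)&=(2-2g)W_{g-1,2}(z,z)+2\sum_{\substack{g_1+g_2=g\\ g_2\ge1}}(1-2g_2)W_{g_1,1}W_{g_2,1}\\
&=(2-2g)P_{g,0}-2\lambda W_{g,1}.
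\end{aligned}
$$
By (17), the first term of (18) is $\mathcal I\big((2-2g)P_{g,0}-2\lambda W_{g,1}\big)$.

For the second term, (17) with $g=0$ gives $\delta\lambda(w)=\mathcal I\big(2\lambda(z)W_{0,2}(z,w)\big)$. So $\delta\Phi(w)=\mathcal I\big(\lambda(z)\eta(z,w)\big)$ up to a constant. The constant is irrelevant, because the odd form $W_{g,1}$ has no residue at a ramification point. As in the proof of (A),
$$\sum_p\operatorname*{Res}_{w=p}\eta(z,w)W_{g,1}(w)=W_{g,1}(z)-W_{g,1}(\sigma z)=2W_{g,1}(z).$$
So the second term of (18) is $\mathcal I(2\lambda W_{g,1})$.

Adding the two terms gives $\delta\mathcal F_g=\mathcal IP_{g,0}$, which equals $\delta F_g$ by (5). This holds for every edge, and $F_g(0)=0$. ∎

## 7. Consequences and scope

**Nekrasov partition functions.** Put $\hbar^2=-\epsilon_1\epsilon_2$ and $\beta\hbar=\epsilon_1+\epsilon_2$. Two pairs of pants joined by one edge give the $SU(2)$ theory with $N_f=4$. Replacing one or both by caps gives $N_f=0,1,2,3$. One pair of pants with a loop gives the $\mathcal N=2^*$ theory. Chains and cycles give linear and cyclic quivers.

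In these cases the AGT relation is a theorem: $Z$ equals the instanton partition function up to an explicit $U(1)$ factor ([AFLT, HJS] and their decoupling limits). So, up to that factor, **the all-genus expansion of each of these Nekrasov functions is computed by topological recursion on its Seiberg–Witten curve**. The recursion is CEO for $\epsilon_1=-\epsilon_2$ and refined otherwise. This includes every gauge theory treated in [FMW].

**Continuation to strong coupling.** The function $\mathcal F_g$ depends only on $(\Sigma,\pi,\lambda,B)$. So for $c=1$ and $g\ge2$, the function $F_g(q)+\mathcal F_g(0)$ continues analytically along every deformation of $(C_q,\phi)$ that keeps the zeros of $\phi$ simple and its pole orders fixed. Different pants decompositions lead to the same free energies, evaluated with different normalizations of $B$.

**A check.** For two caps with $\Lambda_1=\Lambda$ and $\Lambda_2=0$,
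$$Z=1+\frac{q\Lambda^2}{2\hbar^4\Delta}+O(q^2),\qquad \phi=\Big(u+\Lambda x+\frac{q\Lambda}x\Big)\frac{dx^2}{x^2}.$$
The period condition gives $u=a^2+q\Lambda^2/2a^2+O(q^2)$. To first order in $q$, equation (5) gives $F_0=q\Lambda^2/2a^2$, and it gives $q\Lambda^2/8a^4$ for the coefficient of $\beta^2$ in $F_1$. Both agree with the expansion of $Z$.

**Scope.** The results hold order by order in $\hbar$, and no summability in $\hbar$ is claimed. The closed formula in (D) is proved for $c=1$ and $g\ge2$; in the other cases $F_g$ is given by (5). On a curve with no regular puncture, such as that of the pure theory, (C) covers only collections of degenerate fields with $\sum\alpha_i=0$.
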